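# The curvature integral of a Kähler manifold with bisectional curvature bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a complete Kähler manifold with holomorphic bisectional curvature at least $-1$, the $L^1$ norm of the curvature on a unit ball is bounded by a constant depending only on the dimension. No lower volume bound is assumed. This answers Yau's Cohn-Vossen problem for scalar curvature, which is the degree-one case of the Yau–Yang conjecture, for all complete Kähler manifolds with nonnegative bisectional curvature.

## 1. Introduction

Yau [Yau, Problem 9] asked for a higher-dimensional Cohn-Vossen inequality. The scalar curvature case asks whether $r^{2-m}\int_{B(p,r)}\mathrm{Scal}\,dV$ stays bounded on a complete Riemannian $m$-manifold with $\mathrm{Ric}\ge0$. In this generality the answer is no, by examples of Hao–Zhu [HZ] and Xu [X].

Yang [Ya] formulated a Kähler version, now called the Yau–Yang conjecture [DPS1]. Let $(M,\omega)$ be a complete Kähler manifold of complex dimension $n$ with nonnegative bisectional curvature and Ricci form $\rho$. The conjecture is that
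$$r^{2k-2n}\int_{B(p,r)}\rho^k\wedge\omega^{n-k}\qquad(1\le k\le n)$$
is bounded as $r\to\infty$. The case $k=1$ is Yau's scalar curvature question for these manifolds. We settle it in a local and uniform form.

Write $\mathrm{BK}\ge-1$ if $R(X,\bar X,Y,\bar Y)\ge-|X|^2|Y|^2$ for all $(1,0)$-vectors $X,Y$.

**Theorem 1.1.** *Let $M$ be a complete Kähler manifold of complex dimension $n$ with $\mathrm{BK}\ge-1$. Then for every $p\in M$,*
$$\int_{B(p,1)}|\mathrm{Rm}|\,dV\le C(n).$$

Rescaling gives the following.

**Corollary 1.2.** *If $M$ is a complete Kähler manifold with $\mathrm{BK}\ge0$, then for all $p\in M$ and all $r>0$,*
$$\int_{B(p,r)}\mathrm{Scal}\,dV\le C(n)\,r^{2n-2}.$$

The exponent is attained by $\mathbb{CP}^1\times\mathbb C^{n-1}$.

### Previous results

- Petrunin [P] proved the local bound under the stronger hypothesis of a lower bound on *sectional* curvature.
- Shi–Yau [SY] obtained the growth $O(r^{2n-2})$ for $n\geq3$ when the bisectional curvature is nonnegative, bounded and pinched.
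- G. Liu [L2] proved the Yau–Yang estimates for $\mathrm{BK}\ge0$ with *Euclidean volume growth*.
- For Kähler metrics with Ricci curvature bounded below and $\mathrm{Vol}\,B(p,1)\ge v>0$, Liu–Székelyhidi [LS] proved $\int_{B(p,1)}\mathrm{Scal}\le C(n,v)$ in the polarized case. They noted that a bisectional lower bound can replace the polarization. Jiang–Liu [JL] recently removed the polarization altogether. These constants depend on $v$.
- Datar–Pingali–Seshadri [DPS1, DPS2] proved the case $k=n$ when $\mathrm{BK}>0$.

What is new is the collapsed case: we assume no volume bound, curvature upper bound, sectional curvature bound or polarization. Together with [DPS2], Corollary 1.2 proves the whole Yau–Yang conjecture for complex surfaces with $\mathrm{BK}>0$. We do not settle the degrees $2\le k\le n-1$.

### Method

The first step resembles an idea of Liu–Ni [LN]. They deform a closed $(1,1)$-form by $dd^c$ of the time integral of a scalar heat solution. Stokes' theorem conserves top-degree integrals, so a late-time bound on the scalar solution controls the initial data.

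Applied to $\rho$ itself, this needs an integral curvature bound as input. We instead deform $\omega$, using a weighted time integral of the heat kernel. The late-time bound on the kernel keeps the deformed form positive. The initial singularity becomes a logarithmic pole of strength comparable to $\nu\asymp\mathrm{Vol}\,B(p,1)$ (Section 3).

We then let the pole move. A top-degree Stokes identity on the resulting family produces a function $w$ with
$$\frac{\nu}{n+1}\,\rho\le\omega+dd^cw$$
(Section 5). This function is bounded above, and it is bounded below at one well-chosen point (Section 4). Hence the average scalar curvature is $O(1/\nu)$, and the volume cancels.

## 2. Conventions and quoted results

Throughout, $M$ is connected and satisfies the hypotheses of Theorem 1.1. We take $n\ge2$, since the case $n=1$ is contained in [P]. The letters $C,c,C_i,c_i$ denote positive constants depending only on $n$.

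We use $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$, the Riemannian metric $g_{j\bar k}dz^jd\bar z^k$, and
$$dd^c=i\partial\bar\partial,\qquad \Delta=g^{j\bar k}\partial_j\partial_{\bar k},\qquad \rho=-dd^c\log\det g,\qquad S=\mathrm{tr}_\omega\rho=\tfrac14\mathrm{Scal}.$$
The Riemannian Ricci curvature is at least $-2n$. For unit vectors, $0\le R(X,\bar X,Y,\bar Y)+1\le S+n^2$. Polarization gives $|\mathrm{Rm}|\le C(S+n^2+1)$. It therefore suffices to prove
$$\int_{B(p,1)}(S+n^2)\,dV\le C.\tag{2.1}$$
Put $V(x,r)=\mathrm{Vol}\,B(x,r)$ and $V=V(p,1)$. We use Bishop–Gromov comparison freely.

**Heat estimates** ([LY]; see [Da] for the derivative bound). Let $H_t$ be the heat kernel of $\Delta$. For $0<t\le1$ and $d=d(x,y)$,
$$H_t(x,y)\ge\frac{c\,e^{-Cd^2/t}}{V(x,\sqrt t)},\qquad H_t(x,y)+\sqrt t\,|\nabla_yH_t(x,y)|\le\frac{C\,e^{-cd^2/t}}{V(x,\sqrt t)}.\tag{2.2}$$
If $e^f$ solves the heat equation on $M\times(0,\infty)$, then for $0<t\le1$,
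$$tf_t+C_1\ge\tfrac t2|\partial f|^2.\tag{2.3}$$

Fix a large $R=R(n)$ and put $\Omega=B(p,R+1)$. Choose a smooth domain $\Omega'$, possibly with empty boundary, such that $B(p,R)\subset\Omega'\Subset\Omega$. Its Dirichlet heat kernel $H'$ satisfies
$$H'_t(x,y)\ge c/V\qquad\text{for }x,y\in B(p,1),\ \tfrac12\le t\le1.\tag{2.4}$$
Indeed, by the maximum principle $H_t(x,y)-H'_t(x,y)$ is at most the supremum of $H_{t'}(x,y')$ over $t'\le1$ and $y'\notin B(p,R)$. By (2.2), this is at most half the lower bound for $H_t(x,y)$ once $R$ is large.

**Ricci limits** ([CC, Theorems 2.1, 3.1, 5.9]). Consider a pointed Gromov–Hausdorff limit of complete Riemannian $2n$-manifolds with a uniform lower Ricci bound. If the volumes of the unit balls at the base points stay bounded below, points with tangent cone $\mathbb R^{2n}$ are dense in the limit. If these volumes tend to zero, the limit has Hausdorff dimension at most $2n-1$.

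**Holomorphic charts** ([LS, Theorem 1.4]). Call $B(y,r)$ *regular* if it has a holomorphic chart $F:B(y,r)\to\mathbb C^n$ that changes distances by at most $r/100$. There is $\epsilon=\epsilon(n)>0$ such that $B(y,r)$ is regular whenever $r\le\epsilon$ and $B(y,r/\epsilon)$ is within Gromov–Hausdorff distance $\epsilon r$ of the ball of the same radius in $\mathbb C^n$.

**Pluripotential theory** ([BT], [GZ]). Write $\omega_u=\omega+dd^cu$ and $\mathrm{MA}(u)=(2\pi)^{-n}\omega_u^n$. Let $\mathcal P$ be the set of bounded, compactly supported $\omega$-plurisubharmonic ($\omega$-psh) functions on $M$. The Monge–Ampère energy of $u\in\mathcal P$ is
$$E(u)=\frac1{(n+1)(2\pi)^n}\sum_{j=0}^n\int_Mu\,\omega_u^j\wedge\omega^{n-j}.$$

**(P1)** Top-degree mass is conserved: $\int_M(\omega_u^n-\omega^n)=0$ for $u\in\mathcal P$. Moreover, for $u,v\in\mathcal P$,
$$\int(v-u)\,\mathrm{MA}(v)\le E(v)-E(u)\le\int(v-u)\,\mathrm{MA}(u).$$
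The usual integrations by parts apply because the supports are compact. In particular, $E$ is increasing, and it is continuous under uniform convergence with supports in a fixed compact set.

**(P2)** If $\psi$ is bounded and continuous, the supremum $P(\psi)$ of all $\omega$-psh functions below $\psi$ is $\omega$-psh. Its Monge–Ampère measure is carried by $\{P(\psi)=\psi\}$.

**(P3)** If $u\le v$ are locally bounded $\omega$-psh functions on an open set, then $\mathrm{MA}(u)\le\mathrm{MA}(v)$ on $\{u=v\}$.

Facts (P2) and (P3) also hold on the product of a disc with $M$, for the pullback of $\omega$ and with $n+1$ in place of $n$.

## 3. A heat deformation of the Kähler form

We need the matrix Harnack inequality of Cao–Ni [CN], with error terms for the lower curvature bound.

**Lemma 3.1.** *If $u>0$ solves $u_t=\Delta u$ on $M\times(0,\infty)$, then for $0<t\le1$,*
$$dd^c\log u\ge-\Big(\frac1t+C_2+t\,\frac{u_t}u\Big)\omega.$$

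*Proof.* By shifting time and passing to a limit, we may assume that $u$ is smooth and positive up to $t=0$. Put $f=\log u$, so that $f_t=\Delta f+|\partial f|^2$. The operator
$$\mathcal L=\partial_t-\Delta-2\,\mathrm{Re}\langle\partial f,\partial\,\cdot\,\rangle$$
satisfies $\mathcal Lf_t=0$.

Let $\lambda=\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $dd^cf$. At a given point and time, choose holomorphic normal coordinates diagonalizing $dd^cf$. The smooth function $\tilde\lambda=f_{1\bar1}/g_{1\bar1}$ is at least $\lambda$, with equality at that point and time. Differentiating the equation for $f$ twice gives, there,
$$\begin{aligned}
\mathcal L\tilde\lambda&=\sum_aR_{1\bar1a\bar a}(\lambda_a-\lambda)+\sum_{a,b}R_{1\bar1a\bar b}f_{\bar a}f_b+\lambda^2+\sum_a|f_{1a}|^2\\
&\ge-(\Delta f-n\lambda)-|\partial f|^2+\lambda^2=\lambda^2+n\lambda-f_t.
\end{aligned}$$
Set $Y=-\lambda-tf_t-C_1-n$. By (2.3), $-\lambda-n\ge Y+\frac t2|\partial f|^2$. Wherever $Y>0$ we therefore have, in the barrier sense,
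$$\mathcal LY\le-(-\lambda)(-\lambda-n)\le-Y^2-tY|\partial f|^2.$$

For $r\ge1$ take a standard distance cutoff $0\le\chi\le1$, equal to $1$ on $B(p,r)$ and supported in $B(p,2r)$. It satisfies $|\partial\chi|^2/\chi\le C/r$ and $-\Delta\chi\le C/r$ in the barrier sense. At a positive maximum of $t\chi Y$ on $M\times[0,1]$ we have $\partial Y=-Y\partial\chi/\chi$. Hence
$$\begin{aligned}
0\le\frac{\mathcal L(t\chi Y)}Y&\le\chi-t\chi Y-t^2\chi|\partial f|^2+2t|\partial f||\partial\chi|+t\Big(\frac{2|\partial\chi|^2}\chi-\Delta\chi\Big)\\
&\le1-t\chi Y+C/r.
\end{aligned}$$
Letting $r\to\infty$ gives $Y\le1/t$. ∎

Since $dd^cu\ge u\,dd^c\log u$, the lemma bounds every eigenvalue of $dd^cu$ from below. Their sum is $u_t$, so we also get an upper bound:
$$dd^cu\le(a\,u_t+b\,u)\,\omega,\qquad a=1+(n-1)t,\quad b=(n-1)(t^{-1}+C_2).$$
Because $b/a=(n-1)/t+O(1)$, the equation $(a\kappa)'=b\kappa$ has a solution with $ct^{n-1}\le\kappa(t)\le Ct^{n-1}$ on $(0,1]$. Then
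$$\kappa\,dd^cu\le\partial_t(a\kappa u)\,\omega.\tag{3.1}$$
This is the pointwise inequality behind Ni's monotonicity formula [N] in the case of holomorphic curves.

For $x\in\Omega$ and $y\ne x$, define
$$G_x(y)=\int_0^1\kappa(t)H_t(x,y)\,dt.$$

**Proposition 3.2.** *There is a number $\nu=c_0V\le\frac12$ with the following property. For each $x\in\Omega$ there is a compactly supported $\omega$-psh function $\varphi_x$ on $M$, smooth away from $x$, such that*
$$-VG_x\le\varphi_x\le0\ \text{ on }M\setminus\{x\},\qquad \varphi_x\le2\nu\log d(x,\cdot)^2\ \text{ on }B(x,1).\tag{3.2}$$

*Proof.* For $x\in\Omega$ the volume $V(x,1)$ is comparable to $V$. Away from $x$, the kernel $H_t(x,\cdot)$ tends to zero locally smoothly as $t\to0$. Integrating (3.1) gives
$$dd^cG_x\le a(1)\kappa(1)H_1(x,\cdot)\,\omega\le\frac CV\,\omega\qquad\text{on }M\setminus\{x\}.\tag{3.3}$$

Write $d=d(x,\cdot)$. On $B(x,1)$, integrate the lower bound in (2.2) over $[\frac12,1]$ and over $[d^2,1]$. This gives, respectively,
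$$VG_x\ge c_1,\qquad G_x\ge c_1\log d^{-2}.$$
Where $d\ge1$, the upper bound in (2.2) and the inequality $V(x,\sqrt t)\ge ct^nV$ give
$$V(G_x+|\nabla G_x|)\le C\int_0^1t^{-3/2}e^{-cd^2/t}\,dt\le C/d.\tag{3.4}$$

Choose a smooth convex function $\Gamma$ with $\Gamma(q)=0$ for $q\le c_1/4$ and $\Gamma(q)=q-c_1/2$ for $q\ge3c_1/4$. Put
$$\varphi_x=-c_2\,\Gamma(VG_x),\qquad 0<c_2\le1.$$
By (3.4), $\varphi_x$ has compact support. The function $\Gamma''(VG_x)$ vanishes on $B(x,1)$, and $0\le\Gamma'\le1$. So (3.3) and (3.4) give $dd^c\varphi_x\ge-Cc_2\,\omega$ away from $x$.

For small $c_2$, the function $\varphi_x$ is thus $\omega$-psh off $x$, and it extends across $x$ with value $-\infty$. Finally, $\Gamma(q)\le q$ for $q\ge0$, and $\Gamma(q)\ge q/2$ for $q\ge c_1$. This proves (3.2) with $\nu=c_1c_2V/4$. Since $V\le C$, we can also arrange $\nu\le\frac12$. ∎

## 4. A good point

**Lemma 4.1.** *There are $x_0\in B(p,1)$, $\ell>0$, and a holomorphic map $F:B(x_0,2\ell)\to\mathbb C^n$ such that*
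$$F(x_0)=0,\qquad|F|\le1,\qquad|\det dF(x_0)|\ge c,\qquad \varphi_{x_0}\ge-C\ \text{ outside }B(x_0,\ell).$$

Here and below, $\det dF$ is computed in a unitary frame. No lower bound on $\ell$ is claimed.

*Proof.* Put $v(y,r)=r^{-2n}V(y,r)$.

*Claim.* There is $\delta=\delta(n)>0$ with the following property. For any $y$ and any $r\le1$, there is a ball $B(y',r')$ with $d(y,y')\le r/4$ and $\delta r\le r'\le r/4$ that is regular or satisfies $v(y',r')\ge2v(y,r)$.

Suppose not, and take counterexamples $(M_j,y_j)$ with $\delta=1/j$. Rescale them so that $r=1$, and pass to a pointed limit with base point $y_\infty$.

If a subsequence is noncollapsed, some point of $B(y_\infty,1/8)$ has tangent cone $\mathbb R^{2n}$. For large $j$ this gives regular balls of a fixed small radius in $M_j$, a contradiction.

Otherwise the limit has zero $2n$-dimensional Hausdorff measure. Given $\eta>0$, cover $\overline B(y_\infty,1/8)$ by finitely many open balls centred in it, with radii $r_i<1/4$ and $\sum r_i^{2n}<\eta$. For large $j$ the corresponding balls cover $B(y_j,1/8)$, and each has volume ratio less than $2v(y_j,1)$. Hence $V(y_j,1/8)\le2\eta V(y_j,1)$. For small $\eta$ this contradicts Bishop–Gromov, proving the claim.

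Apply the claim repeatedly, starting from $(y_0,r_0)=(p,1)$. Volume ratios at radii at most $1$ are bounded above, so we reach a regular ball $B(y_J,r_J)$ after finitely many steps. The balls are nested, and
$$v(y_j,r_j)\ge c\,2^jV\qquad(0\le j\le J).$$
For $j=J$ this uses Bishop–Gromov and $r_J\ge\delta r_{J-1}$.

Write $r=r_J$, and let $F_0$ be the chart on $B(y_J,r)$. Since $F_0$ is open and changes distances by at most $r/100$, the image of $B(y_J,r/4)$ contains a Euclidean ball of radius $r/5$. Also $V(y_J,r/4)\le Cr^{2n}$. By change of variables, some $x_0\in B(y_J,r/4)$ has $|\det dF_0(x_0)|\ge c$. Then $\ell=r/4$ and $F=(F_0-F_0(x_0))/r$ satisfy the first three assertions.

For $r_{j+1}\le\sqrt t\le r_j$ we have $V(x_0,\sqrt t)\ge c\,2^jVt^n$. For all $t\le1$ we have $V(x_0,\sqrt t)\ge cVt^n$. Outside $B(x_0,\ell)$, estimate (2.2) now gives
$$VG_{x_0}\le C\sum_{j=0}^{J-1}2^{-j}\log\delta^{-2}+C\int_0^{r^2}e^{-c\ell^2/t}\,\frac{dt}t\le C.$$
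The last assertion follows from (3.2). ∎

## 5. From logarithmic poles to the Ricci form

**Proposition 5.1.** *There is a function $w$ on $\Omega$, locally the sum of a psh function and a smooth function, with the following properties.*

1. *$\omega+dd^cw\ge\frac{\nu}{n+1}\rho$.*
2. *$w\le3$.*
3. *$w(x_0)\ge-C$, where $x_0$ is the point of Lemma 4.1.*

We construct $w$ as the renormalized energy of an envelope whose obstacle shrinks to a point. Energies of envelopes were studied by Berman–Boucksom [BB]. Rescaling to the tangent space is in the spirit of Witt Nyström [WN].

### 5.1. The envelopes

A *datum* at $x\in\Omega$ is a pair $D=(F,h)$. Here $F$ is a holomorphic chart near $x$ with $F(x)=0$, and $h$ is a smooth real function near $x$ with $dd^ch=-\omega$. Fix a coordinate ball $W=\{|F|<r_*\}$, with $r_*\le1$, compactly contained in their common domain. We call $D$ *normalized* if $dF(x)$ is unitary and $h(x)=0$.

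Let $s$ be a large integer and let $0\le L\le\nu s$. In this section, the symbols $O(\cdot)$, $o(\cdot)$ and the threshold for $s$ may depend on $M$ and $D$, but not on $L$. On $W$ put
$$Z=e^{s/2}F,\qquad\theta_L=|Z|^2+h-L.$$
The function $\theta_L$ is $\omega$-psh. In the coordinate $Z$, the measure $\mathrm{MA}(\theta_L)$ is the multiple $\sigma$ of Lebesgue measure for which $\sigma\{|Z|^2\le q\}=q^n$.

On $\{\theta_L\le0\}$ we have $|F|^2=O(se^{-s})$. So for large $s$, the function $\psi_L=\min(\theta_L,0)$, extended by zero, is continuous on $M$. On the same set, (3.2) gives
$$\varphi_x\le-2\nu s+O(\log s)\le\theta_L.\tag{5.1}$$
Hence $\varphi_x\le\psi_L$ on $M$, and $u_L:=P(\psi_L)$ belongs to $\mathcal P$.

Let $K_L=\{u_L=\theta_L\}\subset W$. Let $\mu_L$ be the restriction of $\mathrm{MA}(u_L)$ to $K_L$, and let $m(L)$ be its mass. By (P3), $\mu_L\le\sigma$, and equality holds on the interior of $K_L$. By (P2), the rest of $\mathrm{MA}(u_L)$ is carried by $\{u_L=0\}$.

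Suppose $\theta',u'$ come from another datum at $x$, or from another value of $L$. Since $u'\le0$ and $u'\le\theta'$, (P1) gives
$$E(u')-E(u_L)\le\int(\theta'-\theta_L)\,d\mu_L.\tag{5.2}$$
In particular, $L\mapsto-E(u_L)$ is convex with subgradient $m(L)$. Together with (P1), this gives
$$-E(u_{\nu s})=-E(u_0)+\int_0^{\nu s}m(L)\,dL,\qquad0\le-E(u_0)\le m(0)\sup_W|h|.\tag{5.3}$$
Define
$$e_s(D)=-\frac{E(u_{\nu s})}{\nu^n}-\frac{\nu s}{n+1},\qquad w_s(D)=e_s(D)+h(x)+\frac\nu{n+1}\log|\det dF(x)|^2.$$

### 5.2. The contact set

**Lemma 5.2.** *For each datum there are constants $A_\pm\ge0$ such that, for large $s$ and all $0\le L\le\nu s$,*
$$\Big\{|Z|^2<\frac{L-A_-}s\Big\}\subset K_L\subset\Big\{|Z|^2\le\frac{L+A_+}s\Big\}.\tag{5.4}$$
*Consequently*
$$-A_--o(1)\le e_s(D)\le A_++o(1).\tag{5.5}$$
*For a normalized datum one can take $A_+=3$. At $x_0$ there is a datum with the map $F$ of Lemma 4.1, with $h(x_0)=0$, and with $A_-\le C$.*

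*Proof.* **First inclusion.** Suppose that $N$ is an open neighbourhood of $x$ and that, for some $A_1,A_2\ge0$:

- $F$ is holomorphic on $N$, with $|F|\le1$;
- there is an $\omega$-psh function $\tilde h\le A_1$ on $N$ that equals $h$ near $x$;
- $\varphi_x\ge-A_2$ outside a compact subset of $N$.

For any datum we can take $N=W$ and $\tilde h=h$.

At $x_0$, take instead $N=B(x_0,2\ell)$. Let $-h$ be a local Kähler potential with a strict minimum equal to $0$ at $x_0$. For small $\eta>0$, let $\tilde h=\max(h,-\eta)$ near $x_0$, extended by $-\eta$. Then $A_1=0$ and $A_2\le C$.

Put $A_-=A_1+A_2+1$ and $\alpha=(L-A_-)/s$. We may assume $\alpha>0$, and we have $\alpha\le\frac12$. Define
$$\gamma(q)=\begin{cases}q,&q\le\alpha,\\ \alpha+\alpha\log(q/\alpha),&q\ge\alpha.\end{cases}$$
Then $\gamma(q)\le q$, and $\gamma$ is a convex increasing function of $\log q$. Thus $v=\gamma(e^s|F|^2)+\tilde h-L$ is $\omega$-psh on $N$, and
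$$v\le\alpha-\alpha\log\alpha+\alpha s+A_1-L\le-A_2.$$
So $\max(v,\varphi_x)$, extended by $\varphi_x$, is a nonpositive $\omega$-psh function on $M$.

For large $s$ we have $\tilde h=h$ on $\{\theta_L\le0\}$, so this function lies below $\psi_L$. Therefore $u_L\ge v=\theta_L$ on the ball $\{|Z|^2<\alpha\}$ in $W$. This is the first inclusion.

**Second inclusion.** Put $\lambda=(L+B)/s$, where $B\ge1$ is specified below. For large $s$ we have $1/s\le\lambda\le1$. We use one of two barriers $\beta$, defined on a neighbourhood $N$ of $x$.

*(i) Any datum.* Take
$$N=W,\qquad\beta=\lambda\log|F|^2+h,\qquad B=1+\sup_W|h|+|\log r_*^2|.$$
Then $u_L-\beta$ is subharmonic on each punctured complex line through the origin of the chart.

*(ii) A normalized datum.* With $d=d(x,\cdot)$, take
$$N=B(x,\sqrt{\lambda/2}),\qquad\beta=\lambda\log d^2-2d^2,\qquad B=2.$$
We argue as in Liu's three-circle theorem [L1]. Complex lines have Riemannian sectional curvature at least $-2$. The index form of a linear multiple of the parallel field $J\nabla d$ therefore gives
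$$\mathrm{Hess}\,d\,(J\nabla d,J\nabla d)\le1/d+d$$
in the barrier sense. As a function of $d$, $\beta$ is increasing on $N$. In the unit radial $(1,0)$-direction $X$, it follows that
$$\beta_{X\bar X}\le\tfrac14\big(\beta''+(1/d+d)\beta'\big)\le-2+\lambda/2<-1.$$
Since $u_L$ is $\omega$-psh, $u_L-\beta$ has no local maximum in $N\setminus\{x\}$.

In both cases, $u_L-\beta$ obeys the maximum principle on $N\setminus\{|Z|^2\le\lambda\}$. On $\partial N$ we have $u_L-\beta\le-\beta\le B$.

Put $\varepsilon=\sqrt s\,e^{-s/2}$. The set $K_L\cup\{|Z|^2\le1\}$ lies within distance $O(\varepsilon)$ of $x$, hence inside $N$. On this set, away from $x$, both barriers equal $\lambda\log|F|^2+h+O(\varepsilon)$. Thus, there,
$$\theta_L-\beta=|Z|^2-\lambda\log|Z|^2+B+O(\varepsilon).$$
Since $u_L\le\theta_L$ and $\lambda-\lambda\log\lambda\ge0$, the maximum principle gives
$$u_L-\beta\le\lambda-\lambda\log\lambda+B+O(\varepsilon)\qquad\text{on }N\setminus\{|Z|^2\le\lambda\}.$$
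At a point of $K_L$ with $q=|Z|^2>\lambda$, the last two displays imply
$$(\sqrt q-\sqrt\lambda)^2\le q-\lambda-\lambda\log(q/\lambda)\le O(\varepsilon).$$
So $q\le\lambda+1/s$ for large $s$. This is the second inclusion, with $A_+=B+1$.

Finally, (5.4) gives
$$\Big(\frac{(L-A_-)_+}s\Big)^n\le m(L)\le\Big(\frac{L+A_+}s\Big)^n.$$
Inserting this in (5.3) gives (5.5). ∎

### 5.3. Independence of the datum

**Lemma 5.3.** *If $D=(F,h)$ and $D'=(F',h')$ are data at $x$, then $w_s(D')-w_s(D)\to0$.*

*Proof.* Take $L=\nu s$ and put $T=dF'(x)\,dF(x)^{-1}$. Uniformly for bounded $Z$,
$$\theta'_L-\theta_L=|TZ|^2-|Z|^2+h'(x)-h(x)+o(1).$$
By (5.4), the measures $\mu_L$ have uniformly bounded supports in the coordinate $Z$, and they converge to the restriction of $\sigma$ to $\{|Z|^2\le\nu\}$. The limit has mass $\nu^n$ and second moments
$$\int_{|Z|^2\le\nu}Z_j\bar Z_k\,d\sigma=\frac{\nu^{n+1}}{n+1}\,\delta_{jk}.$$
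Hence (5.2) gives
$$\liminf_{s\to\infty}\big(w_s(D')-w_s(D)\big)\ge-\frac\nu{n+1}\big(\mathrm{tr}\,T^*T-n-\log\det T^*T\big).\tag{5.6}$$
The right side is $O(|T-I|^2)$ for $T$ near $I$.

Join $I$ to $T$ by a smooth path $T(\tau)$ in $GL_n(\mathbb C)$, $0\le\tau\le1$. Apply (5.6) to consecutive members of the chain of data $(T(j/k)F,h)$, $0\le j<k$, followed by $D'$. Summing shows that the left side of (5.6) is at least $-O(1/k)$ for every $k$, so it is nonnegative. Exchanging $D$ and $D'$ completes the proof. ∎

### 5.4. Moving the pole

Fix a point of $\Omega$, holomorphic coordinates $z$ near it, and a local potential $\Phi$ with $\omega=dd^c\Phi$. For $x$ in a smaller coordinate ball, put $D_x=(z-z(x),-\Phi)$.

**Lemma 5.4.** *For large $s$, the functions $x\mapsto e_s(D_x)$ are psh and uniformly bounded above.*

*Proof.* Estimate (5.1) and the estimates with barrier (i) are uniform in $x$. This gives the upper bound.

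Fix a large $s$ and take $L=\nu s$. Write $\theta^x,\psi^x,u^x$ for the functions attached to $D_x$. Plurisubharmonicity is local, so we may restrict to $|z(x)-z(x_1)|<e^{-s/2}$ for a fixed $x_1$.

The argument for (5.1) gives $\varphi_{x_1}\le\psi^x$ for all such $x$. Hence the $u^x$ have supports in one compact set. Also $\sup|u^x-u^{x'}|\le\sup|\psi^x-\psi^{x'}|$. By (P1), $E(u^x)$ is continuous in $x$.

Let $x(\zeta)$, $|\zeta|\le1$, be an affine disc in this neighbourhood. On $\mathbb D\times M$ put
$$\Psi(\zeta,y)=\psi^{x(\zeta)}(y),\qquad U=P(\Psi),\qquad U_\zeta=U(\zeta,\cdot).$$
Then $U$ is bounded, and $\varphi_{x_1}\le U_\zeta\le u^{x(\zeta)}\le0$.

*The top power of $\omega_U$ vanishes.* For $y$ in the chart put $\Theta(\zeta,y)=\theta^{x(\zeta)}(y)$. By (P2), $\omega_U^{n+1}$ is carried by $\{U=0\}\cup\{U=\Theta\}$. Both $\omega$ and
$$\omega+dd^c\Theta=e^s\,dd^c|z(y)-z(x(\zeta))|^2$$
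are semipositive forms pulled back from $n$-dimensional complex manifolds. Their $(n+1)$-st powers vanish, so (P3) gives $\omega_U^{n+1}=0$.

*The energy of the slices is harmonic.* This is the standard computation for solutions of the homogeneous Monge–Ampère equation (compare [Do]). For $\chi\in C_c^\infty(\mathbb D)$,
$$\begin{aligned}
(n+1)(2\pi)^n\int_{\mathbb D}E(U_\zeta)\,dd^c\chi&=\int_{\mathbb D\times M}U\,dd^c\chi\wedge\sum_{j=0}^n\omega_U^j\wedge\omega^{n-j}\\
&=\int_{\mathbb D\times M}\chi\,(\omega_U^{n+1}-\omega^{n+1})=0.
\end{aligned}$$
The first equality is Fubini's theorem, since $dd^c\chi$ contains $d\zeta\wedge d\bar\zeta$. It extends to bounded $U$ by local regularization and Bedford–Taylor convergence. The second equality is Stokes' theorem, which applies because $U$ vanishes for $y$ outside a fixed compact set. So $E(U_\zeta)$ agrees almost everywhere with a harmonic function $\mathfrak h$.

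*Boundary values.* Let $|\zeta_0|=1$ and $\eta>0$. The function $\Psi$ is bounded and uniformly continuous. For large $A$, the $\omega$-psh function
$$u^{x(\zeta_0)}(y)-\eta+A\big(\mathrm{Re}(\zeta\bar\zeta_0)-1\big)$$
therefore lies below $\Psi$, and hence below $U$. Together with $U_\zeta\le u^{x(\zeta)}$, this shows that $U_\zeta\to u^{x(\zeta_0)}$ uniformly as $\zeta\to\zeta_0$. So $\mathfrak h$ has boundary values $E(u^{x(\zeta)})$.

Since $E$ is increasing, $E(u^{x(\zeta)})\ge\mathfrak h(\zeta)$ almost everywhere, and then everywhere by continuity. At $\zeta=0$ this reads
$$E(u^{x(0)})\ge\frac1{2\pi}\int_0^{2\pi}E\big(u^{x(e^{i\tau})}\big)\,d\tau.$$
Thus $-E(u^x)$ is psh. ∎

### 5.5. Proof of Proposition 5.1

Put $\hat w(x)=\limsup_{s\to\infty}w_s(D)$, where $D$ is any datum at $x$. By Lemmas 5.2 and 5.3, this is finite and independent of $D$. Let $w$ be its upper semicontinuous regularization.

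Using the data $D_x$, we have locally
$$\hat w(x)+\Phi(x)+\frac\nu{n+1}\log\det(g_{j\bar k})(x)=\limsup_{s\to\infty}e_s(D_x).$$
By Lemma 5.4, the upper semicontinuous regularization of the right side is psh. Since $\rho=-dd^c\log\det g$, this proves property 1.

Normalized data give $\hat w\le3$, which proves property 2.

The datum at $x_0$ from Lemma 5.2 gives
$$w(x_0)\ge\hat w(x_0)\ge-C+\frac\nu{n+1}\log|\det dF(x_0)|^2.$$
Since $|\det dF(x_0)|\ge c$ and $\nu\le\frac12$, property 3 follows. ∎

## 6. Proof of Theorem 1.1

Taking the trace in Proposition 5.1 gives
$$\Delta w\ge\xi:=\frac{\nu}{n+1}S-n\qquad\text{on }\Omega.$$
On $\Omega'$ define
$$f(x,t)=\int_0^t\!\!\int_{\Omega'}H'_{t'}(x,y)\,\xi(y)\,dV(y)\,dt'.$$
Then $(\partial_t-\Delta)f=\xi$, and $f$ vanishes on the parabolic boundary. So $w+f$ is an upper semicontinuous subsolution of the heat equation. The maximum principle gives $w+f\le3$. In particular,
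$$f(x_0,1)\le3-w(x_0)\le C.$$

On the other hand, $\xi\ge\frac\nu{n+1}(S+n^2)-C$, with $S+n^2\ge0$. Using $\int_{\Omega'} H'_t(x_0,y)\,dV(y)\le1$ and (2.4), we obtain
$$f(x_0,1)\ge\frac{c\,\nu}V\int_{B(p,1)}(S+n^2)\,dV-C.$$
Since $\nu=c_0V$, the last two displays prove (2.1), and hence Theorem 1.1. Corollary 1.2 follows by applying the theorem to $r^{-2}\omega$. ∎
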